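# Analytic counterexamples to the conjecture that r+1 tori survive from a resonant torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** A long-standing conjecture of KAM theory says that a resonant torus of multiplicity $r$ leaves at least $r+1$ lower-dimensional invariant tori after any sufficiently small perturbation, at least for most frequencies. It has been stated both for nondegenerate and for convex integrable Hamiltonians. We give analytic counterexamples in both settings. In the nondegenerate case, one arbitrarily small perturbation destroys all these tori, for all nonresonant frequencies in a prescribed region. In the convex case, exactly $r$ tori survive, for all frequencies outside a set of arbitrarily small measure.

## 1. The problem and the results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and
$$H=h(J,y)+f(\theta,x,J,y),\qquad (\theta,x)\in\mathbb T^d\times\mathbb T^r,\quad (J,y)\in\mathbb R^d\times\mathbb R^r .$$
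Call $\omega\in\mathbb R^d$ *nonresonant* if $\omega\cdot\nu\ne0$ for all $\nu\in\mathbb Z^d\setminus\{0\}$. For $f=0$, a torus with frequency $(\omega,0)$ is foliated by the invariant $d$-tori $x=\text{const}$. How many of them survive a small perturbation?

The conjectured answer is at least $r+1$, the minimal number of critical points of a function on $\mathbb T^r$. Kappeler and Pöschel [KP] (quoted in [QLY]) state that this many tori "always survive in a nondegenerate system". Corsi and Gentile [CG] state the conjecture for convex $h$ and most frequencies.

### Previous results

* For convex $h$, the conjecture holds when $d=1$ (Bernstein–Katok [BK]) and when $r=1$ (Cheng [C2]). For $r=1$, at least one torus survives for each Diophantine $\omega$ [C1].
* For general $r$, persistence is known when the averaged perturbation is nondegenerate (Treshchev [Tre], Cheng–Wang [CW], Cong–Küpper–Li–You [CKLY], Li–Yi [LY]). Qian–Li–Yang [QLY] allow the nondegeneracy to appear at a higher order.
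* With no such assumption, at least one torus survives for time-reversibly forced rotators [CG], and for a class of saddle-type $h$ (Trujillo [Tru]).

To my knowledge, the case $d,r\ge2$ with an arbitrary perturbation was open in both settings.

### New results

We work in the domain $|J|,|y|<R$. Let $\|f\|_{\rho,R}$ be the supremum of $|f|$ over complex $|J|,|y|<R$ and $|\operatorname{Im}\theta|,|\operatorname{Im}x|<\rho$.

An **$\omega$-torus** is a map
$$K(\varphi)=(\varphi+u(\varphi),\,x(\varphi),\,J(\varphi),\,y(\varphi)),\qquad\varphi\in\mathbb T^d,$$
such that $t\mapsto K(\varphi+\omega t)$ solves Hamilton's equations for every $\varphi$. Here $u,J$ are continuous with values in $\mathbb R^d$, and $x,y$ are continuous with values in $\mathbb R^r$. Tori with the same image are identified.

For a function $v$ on $\mathbb T^d$, write $\langle v\rangle$ for its mean, $\tilde v=v-\langle v\rangle$, $\|v\|$ for its sup norm, and $\dot v$ for its derivative along $\varphi+\omega t$. We repeatedly use two facts: $\langle\dot v\rangle=0$, and, for nonresonant $\omega$, $\dot v=0$ forces $v$ to be constant.

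The **$C^\ell$-deviation** of an $\omega$-torus is $\|(\tilde u,\tilde x,\tilde J,\tilde y)\|_{C^\ell}$. Unperturbed tori have deviation $0$. A torus that survives in the usual sense of analytic KAM theory has small deviation for each fixed $\ell$.

**Theorem A (nondegenerate case).** *Let $d\ge2$, $r\ge4$ and*
$$h=\tfrac12|J|^2+y_1y_3+y_2y_4+\tfrac12\sum_{j\ge5}y_j^2 .$$
*Let $\Omega\subset\mathbb R^d\setminus\{\omega_1=\omega_2=0\}$ be compact, and let $\rho,R,\eta>0$. There is a real-analytic $f$ with $\|f\|_{\rho,R}<\eta$ such that $h+f$ has no $\omega$-torus for any nonresonant $\omega\in\Omega$.*

Both $D^2h$ and its resonant block $\partial_y^2h$ are invertible. The excluded tori are not assumed to be smooth or close to the unperturbed ones.

Let $DC(\gamma,\tau)$ be the set of $\omega$ with $|\omega\cdot\nu|\ge\gamma|\nu|^{-\tau}$ for all $\nu\neq0$.

**Theorem B (convex case).** *Let $d\ge2$, $r\ge6$, $\tau>d-1$ and $h=\frac12|J|^2+\frac12|y|^2$. There are $\rho>0$ and $\ell\in\mathbb N$ with the following property. For all $\gamma,R,M,\eta>0$ there is a real-analytic $f$ with $\|f\|_{\rho,R}<\eta$ such that, for every $\omega\in DC(\gamma,\tau)$ with $|\omega|<R$, the Hamiltonian $h+f$ has exactly $r$ $\omega$-tori of $C^\ell$-deviation at most $M$.*

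The frequencies in the ball that Theorem B does not cover have measure $O(\gamma)$.

**Scope.** The conjecture therefore fails in both settings, with "sufficiently small perturbation" meaning small in norm, as in [BK, C1, Tru]. It fails even if a small set of frequencies, depending on $f$, may be discarded. Two weaker statements are not decided here:

* that at least one torus survives when $h$ is convex;
* that, for $h+\varepsilon f$ with one fixed analytic $f$, the bad frequencies have measure tending to zero at a rate depending on $f$.

### The idea

Gentile, Bartuccelli and Deane [GBD] study a strongly damped, quasi-periodically forced oscillator. They separate the zero-mode equation from the other Fourier modes and resum the linear terms into the propagator. The poles of this propagator accumulate at $\varepsilon=0$, but friction keeps them off the real axis, so a quasi-periodic solution exists.

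We use this mechanism in reverse.

1. We embed a dissipative subsystem in the Hamiltonian flow. Its Lyapunov function confines every candidate torus to a set where the resummed propagator is known exactly.
2. We make the linear friction vanish along circles, so that the poles become real there.
3. We design the zero-mode equation so that *all its solutions lie on poles, for all frequencies at once*.

The third step is why discarding frequencies cannot help. The embedding uses the classical cotangent lift of a vector field. For Theorem B we also use Takens' idea [Ta] of merging critical points.

## 2. Prescribing the zero-mode equation

Here "polynomial" means a real polynomial in $\cos s$, $\sin s$ and $\omega$.

**Lemma 1.** *Let $\Omega\subset\mathbb R^d$ be compact. Let $P(s,\omega)$ be a polynomial such that $P(\cdot,\omega)$ takes both signs for each $\omega\in\Omega$. Then there is a polynomial $W$, positive on $\mathbb T\times\Omega$, with the following property. On any given complex domain with $|J|$ and $|\operatorname{Im}s|$ bounded, and for all small $\delta>0$, there is a real-analytic function $e(J,s)=\frac12J\cdot J+O(\delta)$, periodic in $s$, with*
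$$\partial_se=\delta\,W(s,\partial_Je)\,P(s,\partial_Je).\tag{1}$$

*Proof.* For small $c>0$, approximate $\max(\pm P,0)+c$ uniformly on $\mathbb T\times\Omega$ by polynomials $W_\pm$. By compactness we can arrange that $W_\pm>0$ on $\mathbb T\times\Omega$ and that
$$I_\pm(\omega):=\pm\int_{\mathbb T}PW_\pm\,ds>0\quad\text{on }\Omega.$$
Put $W=I_-W_++I_+W_-$. Then $\int_{\mathbb T}PW\,ds=0$ for all $\omega$, so $PW=\partial_sk$ for a polynomial $k$.

For small $\delta$, solve $J=\omega-\delta\,\partial_\omega k(s,\omega)$ for $\omega=\omega(J,s)=J+O(\delta)$ by contraction. Set
$$e=J\cdot\omega-\tfrac12\omega\cdot\omega+\delta k(s,\omega).$$
This expression is stationary in $\omega$. Hence $\partial_Je=\omega$ and $\partial_se=\delta\,\partial_sk$. ∎

## 3. Proof of Theorem A

Let $N\ge4$. Let $\mathcal N$ contain one vector from each pair $\pm\nu$ of primitive vectors of $\mathbb Z^2\times\{0\}\subset\mathbb Z^d$ with $|\nu|_\infty\le N$.

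**Lemma 2.** *If $(\omega_1,\omega_2)\neq0$, the function $\nu\mapsto|\omega\cdot\nu|$ on $\mathcal N$ takes some value $\le2|\omega|/N$ exactly once.*

*Proof.* By symmetry and scaling, assume $(\omega_1,\omega_2)=(1,\alpha)$ with $|\alpha|\le1$. The values below $1$ are the numbers $|q\alpha-p|<1$ with $p/q$ reduced and $1\le q\le N$. By Dirichlet's theorem the smallest is at most $1/N$.

If the smallest value is taken twice, adding or subtracting the two relations gives $\alpha=A/Q$ in lowest terms with $Q\le2N$. If $Q\le N$, the value $0$ is taken exactly once. So we may assume $N<Q\le2N$.

Choose $p_1$ and $1\le q_1<Q/2$ with $q_1A-p_1Q=\pm1$. The value $1/Q$ occurs for $q=q_1$, and can otherwise occur only for $q=Q-q_1$. If $Q-q_1>N$, we are done.

Otherwise consider the value $2/Q$. It can occur only for $(p,q)=(2p_1,2q_1)$ and $(p,q)=(A-2p_1,Q-2q_1)$. The first pair is not reduced. The second has $1\le q\le N$, and it is reduced because $q_1p-p_1q=\pm1$. ∎

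Fix a small $\varepsilon>0$, and then $N$ with $2\max_\Omega|\omega|/N<\varepsilon$. Put
$$P(s,\omega)=\prod_{\nu\in\mathcal N}\big((\omega\cdot\nu)^2+\varepsilon^2\cos s\big).$$
For each $\omega\in\Omega$, Lemma 2 shows that $P$, as a polynomial in $\cos s$, has a simple root in $(-1,0]$. So $P$ takes both signs, and Lemma 1 provides $e$. Let $g(\theta)=\delta\sum_{\nu\in\mathcal N}\cos(\nu\cdot\theta)$, and define
$$\begin{aligned}H={}&e(J,x_1+x_2)+\varepsilon\cos x_1+y_1\big(y_3+\varepsilon\sin x_2+\varepsilon\sin^3x_1\big)\\&+\big(y_2+g(\theta)\big)\big(y_4+\varepsilon\sin x_1\big)+\tfrac12\sum_{j\ge5}y_j^2 .\end{aligned}\tag{2}$$
Taking first $\varepsilon$ and then $\delta$ small gives $\|H-h\|_{\rho,R}<\eta$. Suppose that $H$ has an $\omega$-torus, with $\omega\in\Omega$ nonresonant.

**Dissipation.** The momenta $y_3,y_4$ are conserved, hence constant on the torus. With $c=-y_4/\varepsilon$,
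$$\dot x_1=y_3+\varepsilon\sin x_2+\varepsilon\sin^3x_1,\qquad \dot x_2=\varepsilon(\sin x_1-c).$$
Define $E$ on $\mathbb R^2$ by $\partial_1E=\varepsilon(\sin x_1-c)$ and $\partial_2E=-(y_3+\varepsilon\sin x_2+\varepsilon c^3)$. Then
$$\dot E=\varepsilon^2(\sin x_1-c)(\sin^3x_1-c^3)\ge0 .$$
Since $\langle\dot E\rangle=0$, we get $\sin x_1\equiv c$. Thus $x_1$ and $x_2$ are constant. Next, $\dot J=-\dot x_2\nabla g=0$. So $\dot\theta=\partial_Je$ is constant, which gives $\partial_Je=\omega$ and $u=\text{const}$.

**The zero mode.** Put $s=x_1+x_2$ and $\zeta=3\varepsilon\sin^2x_1\cos x_1$. We have
$$\dot x_3=y_1,\qquad \dot x_4=y_2+g,$$
$$\dot y_1=-\partial_se+\varepsilon\sin x_1-\zeta y_1-\varepsilon(y_2+g)\cos x_1,\qquad \dot y_2=-\partial_se-\varepsilon y_1\cos x_2 .$$
The first two equations give $\langle y_1\rangle=\langle y_2+g\rangle=0$. Averaging the last two then gives $\partial_se=0$ and $\sin x_1=0$. By (1), $P(s,\omega)=0$.

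**The other modes.** Differentiating once more gives a forced oscillator with friction $\zeta$:
$$\ddot y_1+\zeta\dot y_1-\varepsilon^2\cos x_1\cos x_2\;y_1=-\varepsilon\,\dot g\cos x_1 .$$
Since $\sin x_1=0$, we have $\zeta=0$ and $\cos x_1\cos x_2=\cos s$. Taking Fourier coefficients in $\varphi$,
$$\big((\omega\cdot\nu)^2+\varepsilon^2\cos s\big)\,\hat y_1(\nu)=\pm\tfrac i2\,\varepsilon\delta\,(\omega\cdot\nu)\,e^{i\nu\cdot u},\qquad\nu\in\mathcal N .$$
The right side never vanishes. But $P(s,\omega)=0$, so the left side vanishes for some $\nu\in\mathcal N$. This contradiction proves Theorem A. ∎

**Remark (a fixed family).** In (2), take instead $e=\frac12|J|^2+\varepsilon(7\sin s-\sin2s)$ and $g=\varepsilon g_0$, where $g_0$ is real entire with no vanishing Fourier coefficient. Then $H=h+\varepsilon f_1+\varepsilon^2f_2$ with $f_1,f_2$ fixed, and $\partial_se=\varepsilon(1+4\cos s)(2-\cos s)$. The same proof shows that, for every nonresonant $\omega$, there is no $\omega$-torus when $\varepsilon$ lies in the dense set $\{2|\omega\cdot\nu|:\nu\ne0\}$.

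## 4. A potential for Theorem B

We construct a potential whose critical set consists of $r$ points and two circles. Each point will carry one torus, and the circles will carry none.

Write $x=(z,n,\beta)\in\mathbb T^3\times\mathbb T^{r-4}\times\mathbb T$, with the coordinates of $z,n$ in $(-\pi,\pi]$. Put
$$\Sigma=\{|z|=1,\ n=0\}\cong S^2\times\mathbb T,\qquad C_\pm=\{z=(0,0,\pm1),\ n=0\},$$
$$V_\lambda=-\tfrac18(|z|^2-1)^2-\tfrac12|n|^2-\tfrac12\lambda^2(z_1^2+z_2^2).$$

**Proposition 3.** *Let $r\ge6$. There are a smooth function $U_*$ on $\mathbb T^r$, points $q_1,\dots,q_r\notin\Sigma$, an integer $\kappa\ge2$, and constants $c>0$ and $0<c_0<\frac12$, such that:*

1. *$U_*=V_{\lambda(\beta)}$ near $\Sigma$, where $\lambda(\beta)=1+c_0\cos\beta$;*
2. *the critical set of $U_*$ is $\mathcal C=C_+\cup C_-\cup\{q_1,\dots,q_r\}$, and $D^2U_*(q_j)=0$;*
3. *$|\nabla U_*(x)|\ge c\operatorname{dist}(x,\mathcal C)^\kappa$.*

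We need a version of Takens' merging procedure that produces polynomial singularities.

**Lemma 4.** *Let $U$ be smooth on an $r$-manifold. Suppose a smooth embedded compact arc in a level set of $U$ contains exactly $m\ge1$ critical points, all interior to the arc, nondegenerate and of the same index $k$. Then $U$ can be changed in an arbitrarily small neighbourhood of the arc so that it has exactly one critical point there. Near that point the new function is a polynomial in suitable coordinates.*

*Proof.* Take the level to be $0$. Choose tubular coordinates $(t,v,v')\in[-2,2]\times\mathbb R\times\mathbb R^{r-2}$ along the arc. Choose the parameter $t$ so that the critical points $t_1,\dots,t_m$ form a symmetric set very close to $0$. Let $p_0(t)=\prod_i(t-t_i)$.

*Normal form.* The normal derivative of $U$ vanishes exactly at the $t_i$, and simply. After a linear change of the normal frame,
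$$U=v\,p_0(t)+O(v^2+|v'|^2).$$
Let $Q_t(v')$ be the part of $U$ that is quadratic in $v'$. Each $Q_{t_i}$ is nondegenerate of index $k-1$.

A substitution $v\mapsto v+S_t(v')$, with $S_t$ a quadratic form, replaces $Q_t$ by $Q_t+p_0(t)S_t$. In this way $Q_t$ can be turned into any smooth path of forms with the same values at the $t_i$. Nondegenerate forms of a given index form a connected set, so we can make every $Q_t$ nondegenerate.

The Morse lemma with parameters $(t,v)$ now gives $U=v\,(p_0(t)+O(v))+Q(v')$, with $Q$ fixed and nondegenerate. Straighten the $m$ zero curves of $p_0(t)+O(v)$, and absorb the remaining nonvanishing factor into $v$. We obtain
$$U=v\,p_0(t)+Q(v').$$

*Merging.* Fix a small $b>0$. Let $\psi(v)$ be even, nondecreasing in $|v|$, smooth for $v\ne0$, equal to $|v|/b$ near $0$, and equal to $1$ for $|v|\ge2b$. Let $\chi(t)$ be a cutoff supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Set
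$$p(t,v)=\chi(t)\prod_i\big(t-\psi(v)t_i\big)+(1-\chi(t))\,p_0(t).$$
By symmetry of the $t_i$, the product is a polynomial in $t$ and $\psi^2$. So $p$ is smooth, and polynomial near the origin. For $1\le|t|\le2$, both $p$ and $\partial_tp$ are nonzero, because $p(\cdot,v)$ is $C^1$-close to $t^m$.

The only critical point of $vp$ with $v=0$ is the origin. At a critical point with $v\ne0$ we would have $|t|<1$, $p=\psi^mp_0(t/\psi)$ and $p_0'(t/\psi)=0$. The roots of $p_0$ are simple, so $p\ne0$ there. Then
$$\partial_v(vp)=p\,(1+mv\psi'/\psi)\ne0,$$
a contradiction.

Finally, replace $U$ by $vp_0+\chi_1(v')\,v(p-p_0)+Q(v')$, where $\chi_1$ is a fixed cutoff equal to $1$ near $0$. Since $v(p-p_0)=O(b)$, there are no critical points with $v'\neq0$ when $b$ is small. ∎

We also use two standard facts of Morse theory.

**(R1)** [Mi, §4]. A Morse function on a compact regular sublevel set can be changed away from the boundary, keeping its critical points and indices, so that the critical value is a strictly increasing function of the index.

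**(R2)** [La, Lemma 2.1]. Suppose the ascending disc of a nondegenerate critical point, for a gradient-like field, is compact up to a level $b$. Then the critical value can be raised to any value below $b$. The change is supported in an arbitrarily small neighbourhood of the disc, and keeps the critical points, their indices and the gradient-like field.

*Proof of Proposition 3.*

**Step 1: a first function.** Put $w=(z,n)$. On $\mathbb R^{r-1}$ the function $V_1$ has three critical points, all nondegenerate. The two poles of the sphere $\{|z|=1,n=0\}$ are maxima with value $0$. The origin has index $r-2$ and value $-\frac18$.

For $2\le|w|\le3$, both $V_1$ and $\sum_j\cos w_j-A$ have negative radial derivative. For large $A$ the first function is the larger there. Passing from the first to the second by a monotone radial cutoff therefore creates no critical points. This gives a Morse function $U_0$ on $\mathbb T^{r-1}$ whose only local maxima are the poles.

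Let $\chi(w)$ be a cutoff equal to $0$ near the sphere and to $1$ near the other critical points. For small $c_1>0$ put
$$U_1=U_0+c_1\chi(w)\cos\beta .$$
Its critical set consists of $C_\pm$ and finitely many nondegenerate points. Their indices take exactly the values $0,\dots,r-1$, and there is a single minimum. The two points over $w=0$ have indices $r-2$ and $r-1$, with values $-\frac18-c_1$ and $-\frac18+c_1$. For large $A$ all the other nondegenerate points lie below the level $-1$, whereas $U_1\ge-\frac12$ on $\Sigma$.

**Step 2: ordering the critical values.** Apply (R1) to $\{U_1\le-1\}$. On the sublevel set of $-\frac1{16}$, choose a generic gradient-like field. Then no orbit ascends from a critical point to one of equal or lower index. Moreover, the ascending manifolds of dimension at most $2$ miss $\Sigma$, since $2+\dim\Sigma<r$.

By (R2), raise all the lower points of index $r-1$ to the level $-\frac18+c_1$. Then raise all the lower points of index $r-2$ to the level $-\frac18-c_1$. The function is unchanged near $\Sigma$. The points of index $k$ now lie on a single level $l_k$, with $l_0<\dots<l_{r-1}<0$.

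**Step 3: merging.** We claim that, for $1\le k\le r-1$, the level $l_k$ contains an embedded arc through all its critical points and disjoint from $\Sigma$. Near each critical point, take the arc to be a null line of the Hessian in Morse coordinates. It remains to join these segments in the regular part of the level.

The regular levels between $l_0$ and $l_{r-1}$ are connected, since they arise from a sphere by attaching handles of index $1,\dots,r-2$. For $k\le r-2$, the regular part of the level $l_k$ is diffeomorphic to a connected level with spheres of codimension at least $2$ removed. It is connected, so the segments can be joined.

For $k=r-1$, the regular part is diffeomorphic to the level just above with finitely many points removed. It has two components, one for each of $C_\pm$. Regard them as vertices, and each critical point as an edge joining the components that contain its two half-cones. This graph is connected, because the critical level is a quotient of the connected level below it. A connected graph on two vertices has an Euler trail, and we join the segments in that order.

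The levels have dimension at least $5$, and each meets $\Sigma$ in a surface or not at all. General position makes the arc embedded and disjoint from $\Sigma$. This proves the claim.

Apply Lemma 4 to each arc. Together with the minimum, this leaves exactly $r$ isolated critical points $q_j$, each with a polynomial germ in suitable coordinates.

**Step 4: final adjustments.** In those coordinates $X$, compose the function with a smooth radial homeomorphism that equals $|X|^2X$ near $0$, is the identity outside a small ball, and is a diffeomorphism away from $0$. The critical point stays isolated, the germ stays polynomial, and the Hessian becomes zero. Łojasiewicz's inequality gives property 3 near $q_j$.

Finally, use a cutoff to replace $V_1$ by $V_{\lambda(\beta)}$ near $\Sigma$. For small $c_0$ the critical set does not change. Near $C_\pm$ this follows from the explicit formula, and on the rest of the support of the cutoff the gradient was bounded away from zero. The circles $C_\pm$ are normally nondegenerate, so property 3 holds everywhere. ∎

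### Passing to analytic functions

Fix $N=\kappa+2$ and $Z=\Sigma\cup\{q_1,\dots,q_r\}$.

**Lemma 5.** *A smooth function $\phi$ on $\mathbb T^r$ that is analytic near $\Sigma$ can be approximated in $C^N$ by analytic functions with the same $N$-jet at every point of $Z$.*

*Proof.* Replace $\phi$, in tiny balls about the $q_j$, by its Taylor polynomials of degree $N$. This is a $C^N$-small change, so we may assume that $\phi$ is analytic near $Z$.

We use Cartan's theorems [Ca]: a closed analytic submanifold of $\mathbb T^r$ is the zero set of a global analytic function, and coherent analytic sheaves on $\mathbb T^r$ have $H^1=0$. Choose an analytic $D$ with zero set $Z$. The section of $\mathcal O/D^{N+1}\mathcal O$ defined by $\phi$ then lifts to a global analytic function $\phi_0$.

The quotient $(\phi-\phi_0)/D^{N+1}$ is smooth on $\mathbb T^r$. Approximate it in $C^N$ by a trigonometric polynomial $\psi$, and take $\phi_0+D^{N+1}\psi$. ∎

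Let $U$ be such an approximation of $U_*$. By Taylor's formula, $|\nabla(U-U_*)|$ is at most an arbitrarily small multiple of $\operatorname{dist}(x,Z)^{N-1}$. Since $\mathcal C\subset Z$, the analytic function $U$ retains properties 2 and 3.

## 5. Proof of Theorem B

### The Hamiltonian

Write $y=(p_z,p_n,p_\beta)$, and near $\Sigma$ let $L=z\times p_z$ be the angular momentum. Applying Lemma 5 to each coefficient, choose the following functions. Each is a homogeneous polynomial in $y$ with coefficients analytic on $\mathbb T^r$.

| Function | Degree in $y$ | Same $N$-jet along $\Sigma$ as |
|---|---|---|
| $\chi(x)$ | 0 | $1$ |
| $a(x)\cdot y$ | 1 | $\lambda(\beta)L_3$ |
| $\Lambda_1,\ \Lambda_2$ | 1 | $L_1,\ L_2$ |
| $\Gamma$ | 3 | $(L\cdot L)\,(L\times z)_3$ |

We also require all the coefficients to have zero $N$-jet at each $q_j$. Fix $\rho>0$ such that these coefficients and $U$ are bounded and holomorphic for $|\operatorname{Im}x|<\rho$. Fix
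$$\sigma=\frac1{10\kappa},\qquad\text{and an integer }\ \ell\ge d+\frac{d+\tau}{\sigma}.$$

Now let $\gamma,R,M,\eta$ be given, and put $\Omega=DC(\gamma,\tau)\cap\{|\omega|\le R\}$. Let $\varepsilon>0$ be small. Below, $C$ and the constants in $O(\cdot)$ do not depend on $\varepsilon$, on $\omega\in\Omega$ or on the torus.

For $\omega\in\Omega$ the set $\omega\cdot\mathbb Z^d$ is dense in $\mathbb R$, since $d\ge2$. By compactness there is a finite set $\mathcal N\subset\mathbb Z^d$ such that each $\omega\in\Omega$ satisfies $|\omega\cdot\nu-\varepsilon|<c_0\varepsilon$ for some $\nu\in\mathcal N$. The numbers $\omega\cdot\nu$ are distinct, so
$$P(\beta,\omega)=\prod_{\nu\in\mathcal N}\big(\varepsilon\lambda(\beta)-\omega\cdot\nu\big)^3$$
takes both signs for each $\omega\in\Omega$. Let $e(J,\beta)$ be given by Lemma 1. Define real-analytic functions $b_1,b_2$ by
$$b_1+ib_2=\delta\sum_{\nu\in\mathcal N}e^{i\nu\cdot\theta}\prod_{\nu'\in\mathcal N\setminus\{\nu\}}\big(\varepsilon\lambda(\beta)-\nu'\cdot\partial_Je\big).\tag{3}$$

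Choose $\delta$ after $\varepsilon$, so small that the following hold.

* The functions $e-\frac12J\cdot J$, $b_1$, $b_2$ and their derivatives up to order three are at most $\varepsilon^{10}$ on the complex domain.
* The weight $W(\beta,\omega')$ of Lemma 1 is positive whenever $\operatorname{dist}(\omega',\Omega)\le2\sup|\partial_Je-J|$.

Set
$$H=\tfrac12|J|^2+\tfrac12|y+\varepsilon a(x)|^2+\varepsilon^2U(x)+\varepsilon\Gamma(x,y)+T,$$
$$T=\chi(x)\big(e-\tfrac12|J|^2\big)+b_1\Lambda_1+b_2\Lambda_2 .$$
Then $\|H-h\|_{\rho,R}=O(\varepsilon)<\eta$.

Small divisors enter only through the following standard estimate.

**Lemma 6.** *If $\omega\in\Omega$ and $\|\tilde v\|_{C^\ell}\le M$, then $\|\tilde v\|\le C\|\dot v\|^{1-\sigma}$.*

*Proof.* Splitting the Fourier series at $|\nu|=A\ge1$ gives $\|\tilde v\|\le CA^{d+\tau}\|\dot v\|+CA^{d-\ell}$. If $0<\|\dot v\|\le1$, take $A=\|\dot v\|^{-\sigma/(d+\tau)}$. The other cases are trivial. ∎

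Consider an $\omega$-torus with $\omega\in\Omega$ and $C^\ell$-deviation at most $M$.

### Step 1. The torus lies near the critical set

Hamilton's equations give
$$\dot x=y+\varepsilon a+\varepsilon\partial_y\Gamma+\partial_yT,\qquad \dot y=-\varepsilon Da^{\mathsf T}(y+\varepsilon a)-\varepsilon^2\nabla U-\varepsilon\partial_x\Gamma-\partial_xT.\tag{4}$$
Let $\mu_0=\|\tilde x\|+\|\tilde y\|$. Since $\dot x$ and $\dot y$ have zero mean,
$$\|\dot y\|\le C(\varepsilon\mu_0+\varepsilon^{10}),\qquad\|\dot x\|\le\|\tilde y\|+C(\varepsilon\mu_0+\varepsilon^{10}).$$
If $\mu_0\ge\varepsilon^9$, two applications of Lemma 6 give $\mu_0\le C(\varepsilon\mu_0)^{1-2\sigma}$. As $\sigma\le\frac1{10}$, in either case $\mu_0=O(\varepsilon^4)$. Hence $\dot x,\dot y=O(\varepsilon^4)$.

The first equation in (4) now gives $y=O(\varepsilon)$, and then $y+\varepsilon a=O(\varepsilon^3)$. The second gives $\nabla U(x)=O(\varepsilon^2)$ on the whole torus.

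By property 3 and the normal nondegeneracy of $C_\pm$, there are two possibilities. Either $x$ stays within $O(\varepsilon^{2/\kappa})$ of one point $q_j$, or it stays within $O(\varepsilon^2)$ of one of the circles $C_\pm$.

### Step 2. Each point $q_j$ carries exactly one torus

Let $m=\|x-q_j\|$ and $\mu=\|\tilde x\|$. Both are small. By the jet conditions at $q_j$ and the bound $y=O(\varepsilon)$, equations (4) become
$$\dot x=y+O(\varepsilon m^N),\qquad\dot y=-\varepsilon^2\nabla U(x)+O(\varepsilon^2m^N).$$
Since $D^2U(q_j)=0$, the oscillation of $\nabla U(x)$ over the torus is $O(m\mu)$. Its mean is $O(m^N)$, by the second equation. Therefore
$$c\,m^\kappa\le\|\nabla U(x)\|\le C(m\mu+m^N).$$
As $N>\kappa$, this gives $m^\kappa\le Cm\mu$. In particular $m^N\le Cm\mu$ and $m\le C\mu^{1/\kappa}$. Consequently
$$\|\dot y\|\le C\mu^{1+1/\kappa},\qquad\|\dot x\|\le\|\tilde y\|+C\mu^{1+1/\kappa}.$$
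Two applications of Lemma 6 give $\mu\le C\mu^{(1+1/\kappa)(1-2\sigma)}$. The exponent exceeds $1$, so $\mu=0$, and then $m=0$.

Thus $x\equiv q_j$. The equations then give $y=0$, $\dot J=0$ and $\dot\theta=J$, so $J=\omega$. Conversely, $\mathbb T^d\times\{q_j\}\times\{\omega\}\times\{0\}$ is an $\omega$-torus of deviation $0$.

It remains to rule out tori near $C_\pm$. Suppose there is one.

### Step 3. Dissipation confines the torus to $\Sigma$

Put $\xi=|z|-1$ and $\Delta=(\xi^2+|n|^2)^{1/2}$. On the torus, $\Delta=O(\varepsilon^2)$ and $y=O(\varepsilon)$. Also $z_3$ has constant sign, with $|z_3|\ge\frac12$.

Near $\Sigma$ write $H=H_0+E$, where
$$H_0=e(J,\beta)+\tfrac12|y|^2-\varepsilon^2\Big(\tfrac18(|z|^2-1)^2+\tfrac12|n|^2\Big)+B\cdot L+\varepsilon|L|^2(L\times z)_3$$
and $B=(b_1,b_2,\varepsilon\lambda(\beta))$. By the jet conditions, $\partial_xE=O(\varepsilon^2\Delta^N)$ and $\partial_yE=O(\varepsilon\Delta^N)$ on the torus. Moreover $dE=0$ wherever $\Delta=0$.

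The function $|L|^2$ Poisson-commutes with every term of $H_0$ except the last. Its own flow fixes $L$ and moves $z$ with velocity $2L\times z$. Since $L\cdot z=0$, this flow changes $(L\times z)_3$ at the rate $-2|L|^2z_3$. Hence, along the flow of $H$,
$$\frac{d}{dt}|L|^2=2\varepsilon z_3|L|^4+O(\varepsilon^3\Delta^N).$$
Averaging gives
$$\langle|L|^4\rangle\le C\varepsilon^2\langle\Delta^N\rangle.\tag{5}$$

Next let $p_\xi=z\cdot p_z/|z|$. The canonical pair $(\xi,p_\xi)$ commutes with $L$ and with $z/|z|$, and $|p_z|^2=p_\xi^2+|L|^2/|z|^2$. Therefore
$$\dot\xi=p_\xi+O(\varepsilon\Delta^N),\qquad\dot p_\xi=\varepsilon^2\xi\,(1+O(\xi))+O(|L|^2)+O(\varepsilon^2\Delta^N),$$
$$\dot n=p_n+O(\varepsilon\Delta^N),\qquad\dot p_n=\varepsilon^2n+O(\varepsilon^2\Delta^N).$$
For small $\varepsilon$ it follows that
$$\frac d{dt}\big(\xi p_\xi+n\cdot p_n\big)\ge\tfrac12\varepsilon^2\Delta^2-C\Delta|L|^2 .$$
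Average this and apply the Cauchy–Schwarz inequality. Using (5), $N\ge4$ and $\Delta=O(\varepsilon^2)$, we get
$$\varepsilon^4\langle\Delta^2\rangle\le C\langle|L|^4\rangle\le C\varepsilon^2\langle\Delta^N\rangle\le C\varepsilon^6\langle\Delta^2\rangle .$$
So $\Delta\equiv0$, and (5) gives $L\equiv0$. Also $p_\xi=\dot\xi=0$, so $p_z=0$. The torus therefore satisfies the exact equations
$$\dot J=0,\qquad\dot\theta=\partial_Je,\qquad\dot\beta=p_\beta,\qquad\dot p_\beta=-\partial_\beta e,\qquad\dot z=B\times z.\tag{6}$$

### Step 4. The zero mode lies on a pole

By (6), $J$ is constant and $\langle\partial_Je\rangle=\omega$. By the choice of $\delta$, the weight $W(\beta,\partial_Je)$ is positive on the torus.

Since $\langle\dot p_\beta\rangle=0$, there is a point $\beta_0$ in the range of $\beta$ with $\partial_\beta e(J,\beta_0)=0$. By (1), $P$ vanishes there. As $P$ is a cube, $\partial_\beta^2e(J,\beta_0)=0$ as well. Hence $\|\dot p_\beta\|\le C\|\tilde\beta\|^2$.

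We have $\langle p_\beta\rangle=0$, so two applications of Lemma 6 give
$$\|\tilde\beta\|\le C\|\tilde\beta\|^{2(1-\sigma)^2}.$$
The exponent exceeds $1$ and $\|\tilde\beta\|=O(\varepsilon^4)$. So $\beta$ is constant.

It follows that $\partial_Je=\omega$, that $u$ is constant, and that $P(\beta,\omega)=0$. Thus $\varepsilon\lambda(\beta)=\omega\cdot\nu$ for exactly one $\nu\in\mathcal N$. Only the corresponding term of (3) is nonzero, so
$$b_1+ib_2=b_0e^{i\nu\cdot\varphi}$$
with a constant $b_0\neq0$. For $\mathsf z=z_1+iz_2$, the last equation of (6) reads
$$\dot{\mathsf z}-i(\omega\cdot\nu)\,\mathsf z=-ib_0e^{i\nu\cdot\varphi}z_3 .$$
The $\nu$-th Fourier coefficient of the left side is $0$. That of the right side is $-ib_0\langle z_3\rangle\ne0$. This is a contradiction.

So there is no torus near $C_\pm$, and the $r$ tori of Step 2 are the only ones. Theorem B is proved. ∎

**Remark.** The construction works for every sufficiently small $\varepsilon$. It has the form $H=h+\varepsilon f_1+\varepsilon^2f_2+T_\varepsilon$, where $f_1,f_2$ are fixed analytic functions and the analytic term $T_\varepsilon$ can be taken smaller than any power of $\varepsilon$.
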